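# The Koecher principle in higher rank and the finiteness of automorphic cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miatello and Wallach conjectured that moderate growth is automatic for automorphic forms on irreducible lattices of higher rank. We determine exactly the commensurability classes for which this is true. It holds for $SL_n(\mathbb Z)$, $n\ge3$, and for every lattice outside one explicit family. It fails in that family, which contains $Sp_{2r}(\mathbb Z)$. The main step is a Hartogs theorem across horospheres. As an application, we prove that the automorphic cohomology of noncompact arithmetic quotients of flag domains is finite dimensional outside that family, with no growth condition imposed.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre, no compact factors, and real rank $r\ge2$. Let $X=G/K$ be its symmetric space, with base point $o$, Cartan involution $\theta$, and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. We write $\langle\ ,\ \rangle$ for the complex bilinear Killing form.

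Let $\Gamma\subset G$ be an irreducible non-uniform lattice. By Margulis's theorem, $\operatorname{Ad}\Gamma$ is arithmetic for a $\mathbb Q$-simple rational structure on the adjoint group.

A *weak automorphic form* is a smooth function on $\Gamma\backslash G$ that is $K$-finite and $Z(\mathfrak g)$-finite. It has *moderate growth* if $|f(g)|\le Ce^{C\,d(o,go)}$.

Such functions arise from cycle spaces. Wells and Wolf [WW] introduced the cycle space of a flag domain $D$ to study Griffiths's automorphic cohomology $H^q(\Gamma\backslash D,\mathcal O(\mathbb E))$. Using the Schubert slices of [HW1], Huckleberry and Wolf [HW2] proved that the double fibration transform to the cycle space is injective for sufficiently negative $\mathbb E$. This turns cohomology classes into weak automorphic forms, but gives no bound on their growth.

### Previous results

The Götzky–Koecher principle says that moderate growth is automatic for holomorphic Hilbert and Siegel modular forms. Miatello and Wallach [MW, p. 415] conjectured that it is automatic for all weak automorphic forms in higher rank; see also the account in [MT]. The best results I know are the following.

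- Miatello and Wallach proved the conjecture for Hilbert-type quotients of products of real hyperbolic spaces.
- Miller and Trinh [MT] proved it for spherical eigenfunctions on $SL_3(\mathbb Z)$ with generic parameter, assuming that the terms of the Fourier expansion are bounded.
- Narita [N] proved it for forms generating quaternionic discrete series on certain groups.
- Finite dimensionality of automorphic cohomology for non-uniform $\Gamma$ was obtained in the $L^2$ setting by Williams [Wi].

### New results

Say that $\Gamma$ is of **Jacobi type** if $\mathfrak g$ is simple and its restricted root system is either

- $G_2$, or
- $C_r$ or $BC_r$ (including $B_2=C_2$), with the normalizer of the highest root space conjugate to a parabolic subgroup defined over $\mathbb Q$.

**Theorem A.**

1. *If $\Gamma$ is not of Jacobi type, every weak automorphic form on $\Gamma\backslash G$ has moderate growth.*
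2. *If $\Gamma$ is of Jacobi type, some subgroup of finite index has a weak automorphic form that is a $Z(\mathfrak g)$-eigenfunction and does not have moderate growth. If $X$ is Hermitian, $\Gamma$ itself has one. If $\mathfrak g$ is $\mathfrak{sp}(p,q)$, $\mathfrak{sp}_{2r}(\mathbb C)$ or $\mathfrak g_2(\mathbb C)$, the form can be taken $K$-invariant.*

Part 1 covers all irreducible lattices in non-simple groups. It also covers all lattices in $SL_n$ over $\mathbb R$, $\mathbb C$ or $\mathbb H$ for $n\geq3$, in $SO(p,q)$ for $p,q\ge3$, and in groups with restricted root system $F_4$, $E_6$, $E_7$ or $E_8$. Within a non-Hermitian commensurability class of Jacobi type, we do not decide which individual lattices fail.

**Corollary B.** *Let $\Gamma$ be torsion free and not of Jacobi type. Let $D$ be a flag domain of $G$ with compact isotropy and base cycle of dimension $q$. Let $\mathbb E$ be a sufficiently negative irreducible homogeneous bundle. Then $H^q(\Gamma\backslash D,\mathcal O(\mathbb E))$ is finite dimensional.*

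This applies to the period domains of even weight whose polarization has at least three positive and three negative directions.

Part 1 comes from a local theorem. Fix a finite-dimensional unitary representation $(\tau,V)$ of $K$ and matrices $A_z\in\operatorname{End}V$ for $z\in Z(\mathfrak g)$. A *solution* is a smooth map $F:G\to V$ with
$$F(gk)=\tau(k)^{-1}F(g),\qquad zF=A_zF .$$
Left translates of solutions are solutions, and $|F|$ is a function on $X$. Every weak automorphic form $f$ is a component of a $\Gamma$-invariant solution: take $V$ dual to the span of the $K$-translates of $Z(\mathfrak g)f$.

For a unit vector $\xi\in\mathfrak p$, choose an Iwasawa decomposition $G=NAK$ with $\xi\in\overline{\mathfrak a^+}$, and put $b_\xi(ne^Ho)=\langle\xi,H\rangle$. Thus $\{b_\xi>0\}$ is a horoball. Call $\xi$ **good** in either of these cases:

- $\xi$ has nonzero components in at least two simple factors of $\mathfrak g$;
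- $\mathfrak g$ is simple and not of type $G_2$, and, if its restricted root system is $C_r$ or $BC_r$, then $\xi$ is not proportional to a longest root.

**Theorem C.** *Let $\xi$ be good and $R>0$. There are a compact set $Q\subset\{b_\xi<-R\}$ and a constant $C$ such that $|F(o)|\le C\sup_Q|F|$ for all solutions $F$.*

In Section 2 we show that failure of this estimate forces a tangent cone of the nilpotent cone to contain a large linear space. The argument combines the FBI transform [S], the idea of Zerner's lemma, and viscosity methods [CIL]. Section 3 shows that this cannot happen for good $\xi$, using elements like the cyclic elements of [K1, EKV]. Section 4 deduces Theorem A(1) and Corollary B. Section 5 constructs the counterexamples.

## 2. A microlocal criterion

Let $\mathcal N\subset\mathfrak p_{\mathbb C}$ be the nilpotent cone. Its tangent cone $\mathcal C_\zeta$ at $\zeta$ is the set of limits of $(\zeta_k-\zeta)/\varepsilon_k$ with $\zeta_k\in\mathcal N$ and $\varepsilon_k\downarrow0$. This is a complex algebraic cone contained in $\zeta^\perp$. Since $\mathcal N$ is $K_{\mathbb C}$-invariant, $\mathcal C_\zeta$ is invariant under translation by $[\mathfrak k_{\mathbb C},\zeta]$.

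**Proposition 1.** *Suppose the conclusion of Theorem C fails for a unit vector $\xi$. Then there is $\eta\in\mathfrak p$ such that $\zeta=\xi+i\eta$ is nilpotent and*
$$(\mathbb C\zeta+\mathfrak c_{\mathbb C})^\perp\subset\mathcal C_\zeta,\qquad\text{where }\ \mathfrak c=\{x\in\mathfrak p:[x,\zeta]=0\}.\tag{$\star$}$$

We say that a real $C^2$ function $\psi$ *touches* $u$ at $z$ if $u-\psi$ has a finite local maximum there. We write $D\psi=2\partial\psi$ for the complex linear form with real part $d\psi$.

For plurisubharmonic (psh) functions $u_k$ that are locally uniformly bounded above, put
$$\limsup\nolimits^*u_k(z)=\limsup_{k\to\infty,\ z'\to z}u_k(z').$$
This function is psh. Suppose $\psi$ touches it at $z$. After adding $|\cdot-z|^2$ to $\psi$ and passing to a subsequence, $\psi$ touches $u_k$ at points $z_k\to z$, and the values converge. We use this standard fact repeatedly.

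### Step 1: reduction to a local estimate

Identify $X$ with $S=NA$, and $\mathfrak s$ with $\mathfrak p$ by $Y\mapsto Y_{\mathfrak p}$. Then $b=b_\xi$ is a homomorphism on $S$. Its kernel $S'$ has Lie algebra $\mathfrak s'\cong\xi^\perp$, of dimension $n$. We use the coordinates $(x,t)\mapsto e^xe^{t\xi}$, with $x\in\mathfrak s'$.

The equations for generators of $Z(\mathfrak g)$ become left-invariant differential equations on $S$. Their principal symbols are scalar: they are the basic invariant polynomials of $\mathfrak g$, restricted to $\mathfrak p_{\mathbb C}$. The common zero set of these symbols is $\mathcal N$. The Casimir equation has principal part $\partial_t^2$ plus a tangential Laplacian. In particular, solutions are real analytic.

Let $m$ be the largest order of these equations. Fix a small $\rho>0$ and put $B=\{|x|\le2\rho,\ -\rho\le t\le0\}$.

Suppose that the solutions with $\|F\|_{C^m(B)}\le1$ are uniformly bounded near $o$. Interior elliptic estimates and a translation along $\xi$ then give $|F(o)|\le C\sup_Q|F|$ for some compact $Q\subset\{b<0\}$. Iterating by left translation replaces $Q$ with the product set $Q^k$, which gives the conclusion of Theorem C.

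We may therefore assume that these solutions are **not** uniformly bounded on any neighbourhood of $o$.

### Step 2: a psh function

For $\mu\in\mathfrak s'^*\setminus0$, put
$$k_\mu(Y)=e^{i\mu(Y)-|\mu|Y^2/2}\Bigl(1+\frac{i\mu(Y)}{2|\mu|}\Bigr),$$
where $Y^2=\langle Y_{\mathfrak p},Y_{\mathfrak p}\rangle$. Lebeau's form of Fourier inversion is $(2\pi)^{-n}\int k_\mu\,d\mu=\delta_0$; see [S].

Choose a cutoff $\chi$ on $S'$, supported in $|x|<2\rho$ and equal to $1$ for $|x|\le\rho$. Define
$$T_\mu F(x,t)=\int k_\mu(Y)\,(\chi F)(e^{-Y}e^xe^{t\xi})\,dY .$$
The substitution $Y=Y(x,\sigma)=\log(e^xe^{-\sigma})$ shows that $T_\mu F$ extends holomorphically to $z$ in a fixed neighbourhood $U$ of $0$ in $\mathfrak s'_{\mathbb C}$.

Left convolution commutes with left-invariant operators. Hence $T_\mu F$ satisfies the same equations as $F$, up to terms coming from the support of $d\chi$. If $\|F\|_{C^m(B)}\le 1$ and $U$ is small, these errors are $O(e^{-2c|\mu|})$ on $U\times[-\rho,0]$. We may take $0<c<\rho/8$.

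Suppose that $T_\mu F(z,0)$ and $\partial_tT_\mu F(z,0)$ decayed exponentially in $|\mu|$, uniformly in such $F$ and in $z$ near $0$. By inversion, the Cauchy data of $F$ on $t=0$ would be holomorphic and uniformly bounded near $0$. The Cauchy–Kovalevskaya theorem would then contradict Step 1.

So there are solutions $F_k$ with $\|F_k\|_{C^m(B)}\le1$, numbers $\lambda_k\to\infty$, unit covectors $\nu_k\to\nu$, and points $z_k^0\to0$, such that
$$G_k=\bigl(T_{\lambda_k\nu_k}F_k,\ \lambda_k^{-1}\partial_tT_{\lambda_k\nu_k}F_k\bigr)\quad\text{satisfies}\quad |G_k(z_k^0,0)|\ge e^{-o(\lambda_k)} .$$
Define psh functions on $U$ by
$$u_k(z)=\max_{-\rho\le t\le0}\Bigl(\frac1{\lambda_k}\log|G_k(z,t)|+\frac t2\Bigr),\qquad u=\limsup\nolimits^*u_k .$$

For $z=x+iy$ and real $\sigma$, the Campbell–Hausdorff formula gives
$$Y(z,\sigma)=Y(x,\sigma)+i\bigl(y+\tfrac12[x,y]\bigr)+O\bigl(|y|(|x-\sigma|+|x|^2+|y|)\bigr).$$
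Here $Y(x,\sigma)$ is real and has length at least $|x-\sigma|/2$. Estimating the kernel, we obtain
$$u(0)=0,\qquad u(x+iy)\le-\nu(y)-\tfrac12\nu([x,y])+C|y|^2+C|z|^3.\tag{1}$$
Shrink $U$ so that also $|G_k|\le Ce^{c\lambda_k}$. Write $\nu=\langle\eta,\cdot\rangle$ with $\eta\in\xi^\perp\subset\mathfrak p$, and put $\zeta=\xi+i\eta$.

### Step 3: touching covectors are characteristic

Left translation to $o$ carries a tangential covector $\omega$ at $(z,t)$ to an element $\tilde\omega\in\xi^\perp_{\mathbb C}$. Put $\kappa=(-\langle\tilde\omega,\tilde\omega\rangle)^{1/2}$. For $\rho$ and $U$ small and $\omega$ near $i\nu$, we have $|\kappa-1|<1/4$.

**Claim.** *If $\Psi$ touches $u$ at $z$, if $u(z)>-c$, and if $\omega=D\Psi(z)$ is near $i\nu$, then $\tilde\omega+\kappa\xi\in\mathcal N$, where $\tilde\omega$ is computed at $(z,0)$.*

Let $\Psi$ touch $u_k$ at $z_k\to z$, and let $t_k$ realize the maximum defining $u_k(z_k)$. For large $k$ we have $t_k\ge-\rho/2$ and $|G_k(z_k,t_k)|\ge e^{-c\lambda_k}$. Put
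$$H_k(w,s)=\frac{G_k(z_k+w/\lambda_k,\ t_k+s/\lambda_k)}{|G_k(z_k,t_k)|}.$$
Maximality gives $|H_k(w,s)|\le\exp(\operatorname{Re}\omega(w)-s/2+o(1))$, locally uniformly. Cauchy's estimates bound the $w$-derivatives of $H_k$. The Casimir equation then bounds the $s$-derivative.

Pass to a subsequence with $t_k\to t_\infty$ and $\lambda_k|t_k|\to s_+\in[0,\infty]$, along which $H_k$ converges locally uniformly on $\mathbb C^n\times(-\infty,s_+)$. The limit has the form $(H,\partial_sH)$. It is nonzero because $|H_k(0,0)|=1$.

By Liouville's theorem, $H=e^{\omega(w)}g(s)$ with $|g(s)|\le e^{-s/2}$. The lower-order terms and the errors disappear in the limit. Hence
$$P(\tilde\omega+\xi\,\partial_s)g=0$$
for every basic invariant $P$, with $\tilde\omega$ computed at $(z,t_\infty)$.

In particular $g''=\kappa^2g$. The bound as $s\to-\infty$ forces $g$ to be a multiple of $e^{\kappa s}$. The same bound then excludes $s_+=\infty$. So $t_\infty=0$, and $P(\tilde\omega+\kappa\xi)=0$ for all $P$. This proves the claim.

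By (1), the function $-\nu(y)+C|z|^2$ touches $u$ at $0$. Therefore $\zeta\in\mathcal N$. An element commuting with a nilpotent element is orthogonal to it, so $\mathfrak c\subset\xi^\perp\cong\mathfrak s'$.

### Step 4: passage to the tangent cone

Restriction of covectors identifies $\zeta^\perp$ with $\mathfrak s'^*_{\mathbb C}$. We regard $\mathcal C=\mathcal C_\zeta$ and $T=[\mathfrak k_{\mathbb C},\zeta]$ as subsets of that space. Define a bilinear form on $\mathfrak s'_{\mathbb C}$ by
$$\mathsf A(w,Y)=\langle\zeta,[w_{\mathfrak k},Y_{\mathfrak p}]\rangle .$$
It has the following properties, where $x,y$ are real:

- $\mathsf A(w,\cdot)\in T$.
- $\mathsf A(w,Y)-\mathsf A(Y,w)=\langle\zeta,[w,Y]\rangle=i\nu([w,Y])$.
- $|\mathsf A(y,x)|\le C|y|\,|[x_{\mathfrak p},\zeta]|$.
- $q(x):=\frac12\operatorname{Re}\mathsf A(x,x)=\frac12\sum_{\alpha>0}\alpha(\xi)|(x_\alpha)_{\mathfrak p}|^2$, where the $x_\alpha$ are the root components of $x$.

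Thus $q\geq0$, and its kernel is $\{x:[x_{\mathfrak p},\xi]=0\}$. Letting $\varepsilon\to0$, put
$$v(w)=\limsup\nolimits^*\ \varepsilon^{-2}\bigl(u(\varepsilon w)-\operatorname{Re}i\nu(\varepsilon w)\bigr)-\tfrac12\operatorname{Re}\mathsf A(w,w).$$
This function is psh on $\mathfrak s'_{\mathbb C}$. By (1) it is at most $-q(x)+\operatorname{Im}\mathsf A(y,x)+C|y|^2$. Hence
$$v(0)=0,\qquad v(x+iy)\le-q(x)+C|y|\bigl(|y|+|[x_{\mathfrak p},\zeta]|\bigr).\tag{2}$$
Moreover,
$$\psi\text{ touches }v\text{ at }w\quad\Longrightarrow\quad D\psi(w)\in\mathcal C.\tag{3}$$

To see (3), apply the claim to the functions $\operatorname{Re}\bigl(i\nu(z)+\frac12\mathsf A(z,z)\bigr)+\varepsilon^2\psi(z/\varepsilon)$. They touch $u$ at points $\varepsilon(w+o(1))$. The left-invariant vector field of $Y$ is $Y+\frac12[z,Y]+O(|z|^2)$. So the translated covector is
$$i\nu+\varepsilon\bigl(\mathsf A(w,\cdot)+D\psi(w)\bigr)+o(\varepsilon).$$
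Therefore $\mathsf A(w,\cdot)+D\psi(w)\in\mathcal C$, and (3) follows from $\mathcal C+T=\mathcal C$.

### Step 5: the Levi form

The annihilator of $T$ is $Z=\{Y\in\mathfrak s'_{\mathbb C}:[Y_{\mathfrak p},\zeta]=0\}$. Write $Y=Y_1+iY_2$ with $Y_1,Y_2$ real. On $Z$, the Hermitian form $q(Y_1)+q(Y_2)$ has kernel $\mathfrak c_{\mathbb C}$. So for small $\epsilon>0$ and any $C'$, the quadratic form
$$\psi_0(x+iy)=-q(x)+\epsilon|[x_{\mathfrak p},\zeta]|^2+C'|y|^2$$
satisfies
$$\psi_0(Y_1)+\psi_0(Y_2)<0\qquad\text{for }Y\in Z\setminus\mathfrak c_{\mathbb C}.\tag{4}$$
For large $C'$, (2) gives $v\le\psi_0-c'\operatorname{dist}(\cdot,\mathfrak c)^2$ with $c'>0$.

Replace $v$ by the upper regularization of $\sup_{a\in\mathfrak c}v(\cdot+a)$. Then replace it by $\sup_a\bigl(v(\cdot+a)-|a|^2/\delta\bigr)$, where $a$ runs over $\mathfrak s'_{\mathbb C}$ and $\delta$ is small. Both operations preserve plurisubharmonicity and (3). Now $v$ is semiconvex and $\mathfrak c$-invariant, and $v-\psi_0$ has a strict maximum at the origin of $\mathfrak s'_{\mathbb C}/\mathfrak c$.

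By Jensen's lemma and Alexandrov's theorem [CIL, Appendix], there is a set $\Omega$ of positive measure on which $v$ is twice differentiable and $\operatorname{Hess}v\le\operatorname{Hess}\psi_0$. By (3), $Dv$ maps $\Omega$ into $\mathcal C$.

Choose an irreducible $T$-invariant subvariety $\mathcal C'\subset\mathcal C$, of least dimension, whose preimage $\Omega'$ in $\Omega$ has positive measure. Almost every $w\in\Omega'$ is a density point of $\Omega'$ and maps to a smooth point of $\mathcal C'$. At such a point, the derivative of $Dv$ takes values in the tangent space of $\mathcal C'$.

Let $Y$ annihilate that tangent space. Then $Y\in Z$, and both $Y$ and $iY$ lie in the kernel of the real quadratic form $\mathsf H=\operatorname{Hess}v(w)$. We have $\bar Y=2Y_1-Y$ and $i\bar Y=2Y_2+iY$. Plurisubharmonicity therefore gives
$$0\le\mathsf H(\bar Y)+\mathsf H(i\bar Y)=4\bigl(\mathsf H(Y_1)+\mathsf H(Y_2)\bigr).$$
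By (4), $Y\in\mathfrak c_{\mathbb C}$.

So the tangent space of $\mathcal C'$ contains $\mathfrak c_{\mathbb C}^\perp$ at these points. By minimality they are Zariski dense in $\mathcal C'$. Hence $\mathcal C'$ is invariant under translation by $\mathfrak c_{\mathbb C}^\perp$. Since $\mathcal C$ is a closed cone, it contains $\mathfrak c_{\mathbb C}^\perp$. This is $(\star)$. ∎

## 3. Tangent cones of the nilpotent cone

Theorem C follows from Proposition 1 and the next result.

**Proposition 2.** *If $(\star)$ holds, then $\xi$ is not good.*

First suppose that $\xi$ has nonzero components $\xi',\xi''$ in two simple factors. Let $\zeta'$ be the component of $\zeta$ in the first. The Killing form of that factor vanishes on $\mathcal N$, so $\mathcal C_\zeta\perp\zeta'$. By $(\star)$, $\zeta'\in a\zeta+\mathfrak c_{\mathbb C}$ for some $a$. Both $\xi'$ and $\xi''$ are orthogonal to $\eta$ and to $\mathfrak c$. Pairing with them gives $a=1$ and $a=0$, a contradiction.

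From now on $\mathfrak g$ is simple and not of type $G_2$.

### 3.1 The slice

The centralizer of $\mathfrak c$ is reductive and $\theta$-stable. So $e=\zeta$ lies in an $\mathfrak{sl}_2$-triple $(e,h,f)$ commuting with $\mathfrak c$, with $h\in\mathfrak k_{\mathbb C}$ and $f\in\mathfrak p_{\mathbb C}$ [KR].

Let $\mathfrak c_1\supset\mathfrak c_{\mathbb C}$ be the centralizer of the triple in $\mathfrak p_{\mathbb C}$. The centralizer of $f$ in $\mathfrak p_{\mathbb C}$ is
$$\mathfrak p_{\mathbb C}^f=\mathbb Cf\oplus\mathfrak c_1\oplus L,\qquad L=\bigoplus_{j\ge1}L_j,$$
where $L_j$ consists of the vectors of $h$-weight $-j$ orthogonal to $e$.

Near $e$, the cone $\mathcal N$ is the product of the $K_{\mathbb C}$-orbit of $e$ and the slice $\mathcal N\cap(e+\mathfrak p^f_{\mathbb C})$. So $(\star)$ implies
$$L\ \text{lies in the tangent cone at }e\text{ of }\ \mathcal N\cap(e+\mathfrak p_{\mathbb C}^f).\tag{5}$$

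This condition is invariant under $K_{\mathbb C}$. By [Se], we may conjugate so that $f=\bar e$. The triple then spans the complexification of a $\theta$-stable subalgebra $\mathfrak{sl}_2(\mathbb R)$. Put $\xi_1=e+f\in\mathfrak p$, and choose $E\ne0$ in this subalgebra with $[\xi_1,E]=2E$.

**Lemma 3.** *Let $w$ be the largest index with $L_w\ne0$. Let $P$ be a homogeneous $K$-invariant polynomial on $\mathfrak p_{\mathbb C}$ of degree $\delta>0$, with $P(e+y)\ne0$ for some $y\in L_j$. Then $m=2\delta/(j+2)$ is an integer, and*
$$m(j+2)\le2+(m-2)(w+2).$$

*Proof.* The polynomial $P(e+tf+x+y)$ is weighted homogeneous of weight $2\delta$. Here $t$ has weight $4$, coordinates on $\mathfrak c_1$ have weight $2$, and coordinates on $L_i$ have weight $i+2$.

On $\mathcal N$ we have $2t\langle e,f\rangle=-\langle x,x\rangle$. Substitute this for $t$. The resulting polynomial contains a monomial of degree $m$ in the $L_j$-coordinates alone.

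By (5), its homogeneous part of lowest degree vanishes on $L$. So that part has degree at most $m-1$, and each of its monomials contains a $\mathfrak c_1$-coordinate. Comparing weights gives the inequality. ∎

**Lemma 4.** *For each $y\in L$, there is an abelian subspace $\mathfrak e_y\subset\mathfrak c_1$ of dimension at least $r-1$ that consists of nilpotent elements and commutes with $y$.*

*Proof.* The condition on $y$ is Zariski closed, so it suffices to treat a nonempty open set of $y$.

We use three facts from [KR]. Regular elements are dense in $\mathcal N$, and hence in the slice. At a regular $x\in\mathcal N$, the centralizer $\mathfrak p^x_{\mathbb C}$ is the conormal space of $\mathcal N$. It has as a basis the gradients of the $r$ basic $K$-invariants. These gradients commute and have positive weights for a triple through $x$. So $\mathfrak p^x_{\mathbb C}$ is abelian and consists of nilpotent elements.

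By (5) and curve selection with parameters (Whitney's wing lemma), there is a holomorphic family
$$x(y,s)=e+s^N\bigl(y+O(s)\bigr)$$
in the slice, regular nilpotent for $s\ne0$, with $y$ ranging over an open subset of $L$.

Let $\mathfrak e$ be a limit of $\mathfrak p_{\mathbb C}^{x(y,s)}$ as $s\to0$. It centralizes $e$. Differentiating in $y$ shows that $\mathfrak e\perp L$. Since $\mathfrak p^e_{\mathbb C}$ is dual to $\mathfrak p^f_{\mathbb C}$, we get $\mathfrak e\subset\mathbb Ce\oplus\mathfrak c_1$. Put $\mathfrak e_y=\mathfrak e\cap\mathfrak c_1$.

Let $v\in\mathfrak e_y$ be a limit of vectors $v_s$ with $[v_s,x(y,s)]=0$. Pair this equation with $\mathfrak g^e_{\mathbb C}$ and divide by $s^N$. In the limit, $[v,y]\perp\mathfrak g_{\mathbb C}^e$. But $[v,y]\in\mathfrak g_{\mathbb C}^f$, so $[v,y]=0$. ∎

**Lemma 5.** *Let $j$ be the largest even index with $L_j\neq0$. Let $\mathfrak g'\subset\mathfrak g$ be a $\theta$-stable semisimple subalgebra with classical simple factors. Suppose that $\mathfrak g'_{\mathbb C}$ contains the triple and that $L_j\cap\mathfrak g'_{\mathbb C}\ne0$. Then some invariant polynomial of $\mathfrak g'$ of degree $j+2$ is nonzero at $e+y$ for some $y\in L_j\cap\mathfrak g'_{\mathbb C}$.*

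*Proof.* Discard compact factors, and let $V_i$ be the standard modules of the remaining ones. Put $\mathcal A=\bigoplus\operatorname{End}V_i$. In the usual matrix models, $\mathfrak p'_{\mathbb C}$ consists of the elements of $\mathcal A$ that are traceless in each factor and fixed by a finite group $\Sigma$. This group acts on each factor by automorphisms or anti-automorphisms, possibly multiplied by $-1$.

Let $\operatorname{tr}=\sum c_i\operatorname{tr}_{V_i}$, with $c_i>0$ chosen so that $\operatorname{tr}(xy)=\langle x,y\rangle$ on $\mathfrak p'_{\mathbb C}$. The polynomial $P(x)=\operatorname{tr}x^{j+2}$ is $\Sigma$-invariant.

The odd power $e^{j+1}$ lies in $\mathfrak p^e_{\mathbb C}$ and has weight $2j+2$. By the choice of $j$, it vanishes. So $dP=0$ on the conjugacy class of $e$, and the Hessian of $P$ at $e$ descends to $\mathcal A/[e,\mathcal A]\cong\mathcal A^f$. For $y$ of weight $-j$, weight considerations give
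$$P(e+y)=\tfrac{j+2}2\,\Phi(y),\qquad \Phi(y)=\sum_{a+b=j}\operatorname{tr}(e^aye^by).$$

Choose Jordan bases for $e$ consisting of weight vectors. Consider ordered pairs of blocks $k,l$ in the same $V_i$, with highest weights $n_k\equiv n_l \pmod 2$ and $|n_k-n_l|\le j\le n_k+n_l$. Let $\epsilon_{kl}$ be the matrix unit sending the top vector of block $k$ to the vector of weight $n_k-j$ in block $l$. Direct multiplication gives
$$\Phi\Bigl(\sum y_{kl}\epsilon_{kl}\Bigr)=\sum c_i\,y_{kl}y_{lk}.$$
By the Clebsch–Gordan rule, the number of these pairs is $\dim\mathcal A^f_{-j}$. So $\Phi$ is nondegenerate on $\mathcal A^f_{-j}$.

If $j>2$, this space is orthogonal to $e$. If $j=2$, the functional $\operatorname{tr}(ey)=\sum c_iy_{kk}$ is $\Phi$-dual to the non-isotropic vector $\sum\epsilon_{kk}$. In both cases $\Phi$ is nondegenerate on $\mathcal A_{-j}^f\cap e^\perp$. It is therefore nondegenerate on the $\Sigma$-fixed part, which is $L_j\cap\mathfrak g'_{\mathbb C}$. ∎

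### 3.2 Even weights do not occur

Each irreducible $\mathfrak{sl}_2$-module of even highest weight has a line killed by $\xi_1$. For a $\theta$-stable module, this line lies in $\mathfrak p_{\mathbb C}$ exactly when the lowest $h$-weight vector does, as one sees by comparing the dimensions of its $\mathfrak k$- and $\mathfrak p$-parts. This gives an orthogonal decomposition, defined over $\mathbb R$,
$$\mathfrak p_{\mathbb C}^{\xi_1}\cong\mathbb C\xi_1\oplus\mathfrak c_1\oplus\bigoplus_{j\text{ even}}L_j.\tag{6}$$

**Lemma 6.** *$L_j=0$ for all even $j$.*

*Proof.* Otherwise let $j$ be the largest even index with $L_j\ne0$. If $\mathfrak g$ is classical, Lemma 5 contradicts Lemma 3 with $m=2$.

So let $\mathfrak g$ be exceptional. Put $\hat{\mathfrak g}=\mathfrak g$ if $\mathfrak g$ is complex, and $\hat{\mathfrak g}=\mathfrak g_{\mathbb C}$ otherwise. In both cases $\mathfrak p_{\mathbb C}$ embeds in $\hat{\mathfrak g}$.

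**(a) Some $e+y$ with $y\in L_j$ is not nilpotent.**

Choose a real $y_0\ne0$ in the $j$-th summand of (6). Together with $\mathfrak{sl}_2(\mathbb R)$, it generates a $\theta$-stable semisimple subalgebra $\mathfrak l$, whose complexification meets $L_j$ nontrivially.

Let $\mathfrak z$ be the centralizer of $\mathfrak l$. It commutes with $\xi_1$ and $y_0$ and is orthogonal to both, so its real rank is at most $r-2$. By Lemma 4, $(\mathfrak z\cap\mathfrak p)_{\mathbb C}$ contains an abelian space of nilpotent elements of dimension $r-1$. Hence $r\ge3$, and the complex rank $\ell$ of $\mathfrak z$ in $\hat{\mathfrak g}$ is at least $2$.

The centralizer of a $\theta$-stable Cartan subalgebra of $\mathfrak z$ contains $\mathfrak l$. It gives a Levi subalgebra of $\hat{\mathfrak g}$ of corank at least $\ell$. Its simple factors are classical unless $\hat{\mathfrak g}=E_8$ and $\ell=2$.

In that remaining case $r-1\le6$, so $\mathfrak g=\mathfrak e_{8(-24)}$ and $r=4$. A space of nilpotent elements is isotropic, so $\dim(\mathfrak z\cap\mathfrak p)\ge6$. An algebra of complex rank two and real rank one has $\mathfrak p$-part of dimension at most $4$. So $\mathfrak z$ has real rank two, and we may take its Cartan subalgebra in $\mathfrak p$.

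The only possible nonclassical Levi factor is then $\mathfrak e_{6(-26)}$, with restricted root system $A_2$ and Cartan subspace spanned by $\xi_1$ and $y_0$. Since $\xi_1$ is conjugate to $-\xi_1$, the two simple roots take the same value on it, once it is dominant. Since $[y_0,E]\neq0$, the vector $E$ is a sum of two simple root vectors. So $\mathfrak l$ lies in a $\theta$-stable $\mathfrak{sl}_3(\mathbb R)$.

In every case Lemma 5 applies and proves (a).

**(b) Some $K$-invariant of degree $\delta\le14$ is nonzero at $e+y$.**

Since $r\geq3$, the restricted root system is $C_3$, $F_4$, $E_6$, $E_7$ or $E_8$. In the first three cases all basic degrees are at most $12$.

In the last two cases, let $s\ne0$ be the semisimple part of $e+y$. Its centralizer $\hat{\mathfrak g}^s$ contains $\mathfrak e_y$. Suppose that all invariants of degree at most $14$ vanish at $s$.

For $E_7$, only the top basic invariant is then nonzero, so $s$ is regular [K1]. This contradicts $\mathfrak e_y\ne0$.

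For $E_8$ we use the Brieskorn–Slodowy theorem [Sl]. The semisimple rank of $\hat{\mathfrak g}^s$ is the sum of the Milnor numbers of the fibre over $s$ in the versal deformation of the $E_8$ singularity. When the parameters of degrees $2,8,12,14$ vanish, that fibre is
$$Y^2=(X^3+p_{20}X)+g(Z),\qquad g=Z^5+p_{18}Z^2+p_{24}Z+p_{30}.$$
If $p_{20}\ne0$, the cubic has two distinct critical values, so the sum is at most $\deg g'=4$. If $p_{20}=0$, the sum is $2(5-k)$, where $k$ is the number of distinct roots of $g$. The first two power sums of the roots vanish, and $g\ne Z^5$, so $k\ge3$.

Thus $\hat{\mathfrak g}^s$ is simply laced of semisimple rank at most $4$. By Malcev's bounds [Ma], an abelian subalgebra of nilpotent elements in it has dimension at most $6$. This contradicts $\dim\mathfrak e_y\ge7$.

**(c) The index $w$ of Lemma 3 satisfies $w\le2j-1$.**

It suffices to bound the largest odd eigenvalue $d$ of $\operatorname{ad}\xi_1$, if there is one. Choose a Cartan subspace containing $\xi_1$, a restricted root $\beta$ with $\beta(\xi_1)=d$, and a root triple $(X,H,Y)$ for $\beta$. Then $[E,X]=0$.

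Put $H(s)=e^{s\operatorname{ad}E}H$ and $Y(s)=e^{s\operatorname{ad}E}Y$. By (6), $H(s)$ has degree at most $j/2$ in $s$. The degree of $Y(s)$ is $d$.

The triples $(X,H(s),Y(s))$ share the element $X$, and the eigenvalues of $\operatorname{ad}H$ lie in $[-2,2]$. By Kostant's conjugacy lemma [K1], these triples are obtained from $(X,H,Y)$ by $\exp\operatorname{ad}(n_1+n_2)$, where $n_i=n_i(s)$ has $H$-weight $i$.

Then $H(s)=H-n_1-2n_2$, so each $n_i(s)$ has degree at most $j/2$. The exponential series for $Y(s)$ stops at order four. Hence $d\le2j$, and $d$ is odd.

**Conclusion.** By (b), (c) and Lemma 3, we have $m(j+2)\le2+(m-2)(2j+1)$. This says $m\ge4j/(j-1)$. Therefore
$$\delta=\frac{m(j+2)}2\ge\frac{2j(j+2)}{j-1}\ge16$$
for every even $j\geq 2$, contradicting (b). ∎

### 3.3 End of the proof of Proposition 2

By (6) and Lemma 6, $E$ commutes with $\mathfrak p^{\xi_1}\cap\xi_1^\perp$. Choose a Cartan subspace containing $\xi_1$. Then $E$ lies in a single root space $\mathfrak g_\alpha$, and $\xi_1=\alpha^\vee$.

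Suppose that $\beta\perp\alpha$ is a root and that $\alpha+\beta$ is a root. Then $\operatorname{ad}E$ maps $\mathfrak g_\beta$ onto $\mathfrak g_{\alpha+\beta}$. So $E$ fails to commute with $X-\theta X$ for some $X\in\mathfrak g_\beta$, a contradiction. In an irreducible root system of rank at least two other than $G_2$, every root that is not longest admits such a $\beta$. Hence $\alpha$ is a longest root, and $L=L_1$.

Suppose the root system is not $C_r$ or $BC_r$. Then $\alpha$ lies in an $A_2$ of long roots, so our $\mathfrak{sl}_2(\mathbb R)$ is a root subalgebra of a $\theta$-stable $\mathfrak{sl}_3(\mathbb R)$. In terms of symmetric matrices, $e=aa^t$ with $a\in\mathbb C^2\subset\mathbb C^3$ isotropic. Let $e_3$ be the third basis vector. Then $y=\bar ae_3^t+e_3\bar a^t$ lies in $L_1$, and
$$\operatorname{tr}(e+y)^3=3|a|^4\ne0 .$$
So $e+y$ is not nilpotent. Lemma 3 gives $3m\le3m-4$, which is false.

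So the root system is $C_r$ or $BC_r$. Moreover $\mathbb Ce$ is the top $h$-weight space of $\mathfrak p_{\mathbb C}$, so its stabilizer in $K_{\mathbb C}$ is parabolic. Hence $K$ is transitive on the $K_{\mathbb C}$-orbit of this line. Also, $\exp(i\mathbb Rh)\subset K$ rotates the line.

The original $\zeta$ is therefore $K$-conjugate to a positive multiple of $e$. So $\xi=\operatorname{Re}\zeta$ is $K$-conjugate to a multiple of $\alpha^\vee$ and is not good. This proves Proposition 2 and Theorem C. ∎

## 4. Moderate growth

**Proof of Theorem A(1).** Let $F$ be a $\Gamma$-invariant solution, and put $h(x)=d(x,\Gamma o)$.

Reduction theory [B] gives finitely many minimal rational parabolic subgroups $P=P^1A_P$, with $(\Gamma\cap P^1)\backslash P^1$ compact, and base points $o_P$, such that
$$X=\bigcup_P\ \Gamma P^1\exp\bigl(\overline{\mathfrak a_P^+}\bigr)o_P .$$
Here we have moved the base points to absorb the usual shift of the chamber. There is a constant $C_1$ such that, for $p\in P^1$,
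$$h(pe^Ho_P)\le|H|+C_1\quad(H\in\mathfrak a_P),\qquad h(pe^Ho_P)\ge|H|-C_1\quad\bigl(H\in\overline{\mathfrak a_P^+}\bigr).\tag{7}$$

The first inequality follows from cocompactness. For the second, note that the $\Gamma$-orbit of a rational highest weight vector is bounded away from $0$. Applied to the fundamental rational weights, this shows that $b_\xi$ is bounded above on $\Gamma o$, uniformly for unit $\xi\in\overline{\mathfrak a_P^+}$. Now take $\xi=H/|H|$ and use that $b_\xi$ is $1$-Lipschitz.

Every unit vector $\xi\in\overline{\mathfrak a_P^+}$ is good. Indeed, by $\mathbb Q$-simplicity it has a nonzero component in every simple factor. If $\mathfrak g$ is simple, use that the parabolic subgroup defined by $\xi$ is rational and that $\Gamma$ is not of Jacobi type.

Apply Theorem C at $o_P$ with $R=2C_1+2$. A compact set $Q$ that works for $\xi$ also works for all nearby directions. So finitely many sets $Q$ and one constant $C$ serve all directions.

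Let $x=pe^Ho_P$ with $H\in\overline{\mathfrak a_P^+}$ large, and put $\xi=H/|H|$. Translating the estimate gives $|F(x)|\le C\sup_{pe^HQ}|F|$. A point of $pe^HQ$ has the form $p'e^{H+H'}o_P$, with $H'$ bounded and $\langle\xi,H'\rangle<-R$. For $|H|$ large we have $|H+H'|\le|H|-R+1$. By (7), $h\le h(x)-1$ on $pe^HQ$.

So the finite quantity $M(t)=\sup_{h\le t}|F|$ satisfies $M(t)\le CM(t-1)$ for large $t$. Hence $F$ has moderate growth. ∎

**Proof of Corollary B.** For sufficiently negative $\mathbb E$, Schmid's vanishing theorem gives $H^s(D,\mathcal O(\mathbb E))=0$ for $s<q$; see [WW]. The Cartan–Leray spectral sequence then gives
$$H^q(\Gamma\backslash D,\mathcal O(\mathbb E))=H^q(D,\mathcal O(\mathbb E))^\Gamma .$$

By [HW2], the double fibration transform embeds $H^q(D,\mathcal O(\mathbb E))$ equivariantly in the holomorphic sections of a homogeneous bundle on the cycle space. That space is either $G/K$ or a connected complexification of it. So the sections are determined by their restrictions to $G/K$.

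Since $\mathbb E$ is irreducible, $Z(\mathfrak g)$ acts by a character. The invariant classes therefore embed in the weak automorphic forms with a fixed $K$-type and a fixed infinitesimal character. By Theorem A(1), these are automorphic forms. By Harish-Chandra's theorem [HC], they form a finite-dimensional space. ∎

## 5. The counterexamples

We prove Theorem A(2) by forming Poincaré series of growing solutions, as is done in rank one in [MW]. We may assume that $G$ is adjoint.

Let $\alpha$ be the highest root in types $C_r$ and $BC_r$, and the highest short root in type $G_2$. In this section put $\xi=\alpha^\vee$. Let $\mathfrak g_i$ be the $i$-eigenspace of $\operatorname{ad}\xi$, and let $P=MN$ be the parabolic subgroup with Lie algebra $\mathfrak g_{\ge0}$. Then $\mathfrak n=\mathfrak g_1\oplus\mathfrak g_2\oplus\mathfrak g_3$, and $\mathfrak g_3=0$ except in type $G_2$.

We may take $P$ and the grading to be rational. In type $G_2$ this is because isotropic forms are split. The change of $K$ that this may require amounts to a right translation.

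Let $M_J$ be the centralizer of $\mathfrak g_2$ in $M$. Put $J=M_JN$ and $K_J=K\cap J$. The group $M_J$ contains all noncompact simple factors of $M$. So every $g\in G$ can be written $g=xe^{t(g)\xi}k$ with $x\in J$ and $k\in K$.

### 5.1 A Jacobi form

**Lemma 7.** *After passing to a subgroup of finite index, which is unnecessary if $X$ is Hermitian, we have $\Gamma\cap P\subset J$. Moreover, there is a nonzero $(\mathfrak j,K_J)$-module $\mathcal V$ of functions of moderate growth on $(\Gamma\cap P)\backslash J$ such that:*

- *$\mathfrak g_3$ acts by zero, and $\mathfrak g_2$ acts by a nonzero imaginary character;*
- *each $K_J$-type has finite multiplicity.*

*Proof.* The classification of real simple Lie algebras leaves three cases.

*Hermitian $\mathfrak g$.* Here $\mathfrak g_2$ is a line on which $P$ acts by positive scalars, so $\Gamma\cap P\subset J$. Take a nonzero holomorphic cusp form of large scalar weight for $\Gamma$. Let $\varphi$ be a nonzero Fourier coefficient of it along $\exp\mathfrak g_2$, for a nontrivial character.

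The function $\varphi$ and its derivatives are bounded. It is not identically zero on $J$, because $Jo$ is a real hypersurface in $X$. Put $\mathcal V=U(\mathfrak j)\varphi|_J$.

The subalgebra $\mathfrak j_{\mathbb C}\cap(\mathfrak k_{\mathbb C}\oplus\mathfrak p^-)$ acts on $\varphi$ by a character, and the quotient of $\mathfrak j_{\mathbb C}$ by it is $\mathfrak p^+$. Subtract from the central generator of $\mathfrak k$ its component in the $\mathfrak{sl}_2$ of $\alpha$. The result is a central element of $\mathfrak k_J$, whose eigenvalues on $\mathfrak p^+$ are $0$, $i/2$ and $i$ (the Peirce decomposition). The zero eigenspace is the image of $\mathfrak g_2$, which acts on $\mathcal V$ by scalars. By the Poincaré–Birkhoff–Witt theorem, this central element has finite-dimensional eigenspaces on $\mathcal V$.

*Split $G_2$.* Here $J/\exp\mathfrak g_3$ is the classical Jacobi group, $SL_2(\mathbb R)$ acting on the three-dimensional Heisenberg group. This is the group $J$ for $Sp_4(\mathbb R)$. Use the module just constructed there, and pass to a congruence subgroup of $\Gamma$.

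*The algebras $\mathfrak{sp}(p,q)$, $\mathfrak{sp}_{2r}(\mathbb C)$ and $\mathfrak g_2(\mathbb C)$.* Here $M_J$ is $Sp(p-1,q-1)$, $Sp_{2r-2}(\mathbb C)$ or $SL_2(\mathbb C)$. A nontrivial rational character of $\mathfrak g_2$ makes $\mathfrak g_1$ symplectic. Since $M_J$ is simply connected, the Weil representation $\omega$ is a true representation of $J$.

Its Fock model is the polynomial algebra on $\mathbb C^{2p-2}\oplus\mathbb C^{2q-2}$, on $\mathbb C^{2r-2}$, or on $\mathbb C^2$. This is multiplicity free under $K_J$, which is $Sp(p-1)\times Sp(q-1)$, $Sp(r-1)$ or $Sp(1)$. The vacuum vector is $K_J$-fixed.

Let $\mathcal V$ consist of the functions $\Theta(\omega(x)v)$, where $v$ is a polynomial and $\Theta$ is a fixed nonzero theta distribution. These functions have moderate growth. It remains to arrange invariance.

The adelic group of the simply connected form of $G$ has a double cover that splits over the rational points and restricts on $M_J$ to Weil's cover. In the first two cases, pull back the metaplectic cover from the symplectic group of the standard module, which contains $\mathfrak g_1$ as a symplectic summand. For $G_2$, take Matsumoto's double cover [Mt], whose restriction to the long-root $SL_2$ is the metaplectic cover.

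This cover also splits over the archimedean group and over a small compact open subgroup $K_f$. Pass to the finite-index subgroup of $\Gamma$ consisting of elements of $K_f$ at which these splittings agree with the rational one. For $K_f$ small enough, its intersection with $P$ lies in $J$. That intersection fixes $\Theta$, by the rational invariance of the adelic theta distribution [We]. ∎

### 5.2 A growing solution

Choose an irreducible representation $\tau$ of $K$ such that $\mathcal W=(\mathcal V\otimes\tau)^{K_J}$ is nonzero. In the last case of Lemma 7, take $\tau$ trivial. The space $\mathcal W$ is finite dimensional. For $w:\mathbb R\to\mathcal W$, put
$$F_w(xe^{t\xi}k)=\tau(k)^{-1}w(t)(x).$$

The algebra $Z(\mathfrak g)$ preserves this class of functions. It acts on $w$ by ordinary differential operators whose coefficients are polynomials in $e^t$, since $Y\in\mathfrak g_l$ acts as $e^{lt}Y$.

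Write $w=e^{\rho_0t}w_1$, with the constant $\rho_0\ge0$ chosen to remove the first-order term in the Casimir equation. With eigenvalue $\Lambda$, suitably normalized, that equation becomes
$$w_1''=\bigl(2c\,e^{4t}+e^{2t}A_2+e^tA_1+A_0+\Lambda\bigr)w_1.\tag{8}$$
Here $A_i\in\operatorname{End}\mathcal W$, and the scalar $c>0$ comes from the character of $\mathfrak g_2$.

Given $\sigma>0$, choose $\Lambda$ so large that the Hermitian part of the coefficient in (8) is at least $\sigma^2+ce^{4t}$. For every solution, $|w_1|$ is then convex and satisfies
$$|w_1|''\ge(\sigma^2+ce^{4t})|w_1|.\tag{9}$$

Take solutions with $w_1(-T)=0$ and $|w_1(0)|=1$. By (9) and the maximum principle, they are bounded by $e^{\sigma t}$ on $[-T,0]$. Letting $T\to\infty$ gives a nonzero solution that is $O(e^{\sigma t})$ as $t\to-\infty$.

The solutions with this decay form a finite-dimensional $Z(\mathfrak g)$-module, since (8) gives the same decay for their derivatives. Choose a joint eigenvector $w$. Then $|w_1|$ is increasing, and (8) and (9) give
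$$\exp(c_1e^{2t})\le|w(t)|\le\exp(c_2e^{2t})\qquad(t\gg0),\tag{10}$$
with $c_1,c_2>0$.

### 5.3 The Poincaré series

Put
$$f(g)=\sum_{\gamma\in(\Gamma\cap P)\backslash\Gamma}F_w(\gamma g).$$

By reduction theory, a basis of $\mathcal W$ is dominated by a minimal-parabolic Eisenstein series of $M_J$ with large real parameter, or by a constant if $M_J$ is anisotropic. Take $\sigma$ large. Induction in stages then gives a convergent positive Eisenstein series $\mathcal E$ on $G$, of moderate growth [HC], such that
$$\sum_{t(\gamma g)\le T}|F_w(\gamma g)|\le\mathcal E(g)\,\sup_{t\le T}e^{-\sigma t}|w(t)|\qquad\text{for all }T.\tag{11}$$

Let $v$ be a rational vector spanning $\bigwedge^{\dim\mathfrak n}\mathfrak n\subset\bigwedge^{\dim\mathfrak n}\mathfrak g$, and let $a>0$ be its $\xi$-weight. Then $|g^{-1}v|=e^{-a\,t(g)}|v|$. Since $\Gamma v$ lies in a lattice, $t(\gamma g)$ is bounded above for $g$ in a compact set. So the series converges locally uniformly. By elliptic regularity, its components are smooth $K$-finite eigenfunctions of $Z(\mathfrak g)$ on $\Gamma\backslash G$.

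It remains to exclude cancellation. Let $\gamma\notin P$. By the Bruhat decomposition, the lowest $\xi$-weight occurring in $\gamma^{-1}v$ is $a\cos\vartheta$, where $\vartheta$ is the angle between $\alpha$ and a different root of the same length. This weight is at most $a/2$. The corresponding component of $\gamma^{-1}v$ is a nonzero vector in a fixed lattice. Hence, for fixed $x\in J$ and all $t\ge0$,
$$t(\gamma xe^{t\xi})\le t/2+C_x .$$

By (10) and (11), the terms with $\gamma\notin P$ contribute at most $\exp(Ce^t)$ to $f(xe^{t\xi})$.

Choose finitely many points $x_i\in J$ such that evaluation at them is injective on $\mathcal W$. By (10), the identity term dominates, and
$$\max_i|f(x_ie^{t\xi})|\ge\exp\bigl(\tfrac12c_1e^{2t}\bigr)\qquad(t\gg0).$$
So some component of $f$ does not have moderate growth. This completes the proof of Theorem A. ∎
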